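\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{dfn}{Definition}[section]
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{theo}[dfn]{Theorem}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{rem}[dfn]{Remark}
\newtheorem{ex}[dfn]{Example}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}

\newcommand{\Der}{\mathord{\mathrm{Der}}}
\newcommand{\End}{\mathord{\mathrm{End}}}
\newcommand{\Spec}{\mathop{\mathrm{Spec}}}
\newcommand{\Univ}{\mathord{\mathscr{U}}}
\newcommand{\Diff}{\mathord{\mathscr{D}}}
\newcommand{\gr}{\mathord{\mathrm{gr}}}
\newcommand{\ten}{\mathbin{\otimes}}

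\begin{document}

\title[On Nakai's conjecture]{On the enveloping algebra of derivations
and Nakai's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The universal enveloping algebra of the derivations of an affine algebra
acts on that algebra by differential operators. Nakai's conjecture
predicts that, in characteristic zero, all differential operators arise in
this way only if the algebra is smooth. We prove the conjecture for all
hypersurfaces, with no restriction on the dimension or the singularities.
We also prove that the normal surfaces for which it fails are exactly
those for which the Zariski-Lipman conjecture fails.
\end{abstract}

\maketitle

\section{Differential operators} \label{sec1}

We fix a field $k$ of characteristic zero. An {\em affine algebra} is a
finitely generated commutative $k$-algebra, and $R$ will always be a
localization of an affine algebra. In this section we describe the
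problem and its history, and collect some standard facts.

Following Grothendieck \cite[\S 16]{EGA}, put $\Diff_{-1}(R)=0$ and
$$ \Diff_{m}(R)=\{P\in\End_{k}(R) \mid
   [P,r]\in\Diff_{m-1}(R) \text{ for all } r\in R\}\;. $$
The union $\Diff(R)$ of these spaces is the algebra of {\em differential
operators} on $R$. We write $T(R)=\Der_{k}(R)$, so that
$\Diff_{1}(R)=R\oplus T(R)$. If $R$ is smooth, then $\Diff(R)$ is
generated by $R$ and $T(R)$. The converse is known as {\em Nakai's
conjecture}, and goes back to Nakai's work on higher order derivations
\cite{Nak}.

Mount and Villamayor \cite{MV} proved the conjecture for irreducible
curves, Ishibashi \cite{Ish} for invariants of finite groups, and Traves
\cite{Tra} for varieties with smooth normalization. For hypersurfaces,
Singh \cite{Sin} settled plane curves and cones in three-space. Later
work treats Fermat hypersurfaces \cite{BV}, isolated singularities of
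modality at most two \cite{LXZ}, and isolated homogeneous singularities
\cite{YZZ}. To our knowledge, the case of a general hypersurface has
remained open.

Becker \cite{Bec} and Rego \cite{Reg} observed that Nakai's conjecture
implies the {\em Zariski-Lipman conjecture} \cite{Lip}, which asserts that
$R$ is smooth if $T(R)$ is projective. The latter holds for hypersurfaces
\cite{SS}. However, a recent preprint \cite{OAI} constructs a singular
normal surface with free tangent sheaf, and such a surface contradicts both
conjectures. One is thus led to ask for which singularities Nakai's
conjecture holds, and whether it can fail for any other reason.

We will prove that it holds for every hypersurface
(Theorem \ref{theo4.1}), and that for normal surfaces it cannot fail for
any other reason (Theorem \ref{theo4.2}). The proofs do not use
\cite{OAI} or \cite{SS}.

\begin{ex} \label{ex1.1} \rm
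(1)
For a multiplicative set $\Sigma\subset R$ one has
$\Diff_{m}(\Sigma^{-1}R)=\Sigma^{-1}\Diff_{m}(R)$ and
$T(\Sigma^{-1}R)=\Sigma^{-1}T(R)$.

(2)
Let $R$ be regular. Then $T(R)$ is projective, and $\gr(\Diff(R))$ is the
symmetric algebra $S_{R}(T(R))$. If $R$ is also a domain, its only
non-zero ideal stable under $T(R)$ is $R$ itself.

(3)
Let $R$ be a domain whose fraction field $K$ has transcendence degree $d$
over $k$. Then $\Diff(R)\subset\Diff(K)$, and $\gr(\Diff(R))$ is a
subalgebra of $\gr(\Diff(K))=S_{K}(T(K))$, a polynomial ring over $K$ in
$d$ variables. The class in $S^{m}_{K}(T(K))$ of an operator $P$ of order
exactly $m$ is its {\em symbol} $\sigma(P)$, and we put $\sigma(0)=0$.
One has $\sigma(PQ)=\sigma(P)\sigma(Q)$.

(4)
Let $R$ be reduced, with normalization $\bar{R}$. By a theorem of
Seidenberg \cite{Sei}, every derivation of $R$ extends to $\bar{R}$.
\end{ex}

\section{The enveloping algebra of derivations} \label{sec2}

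The module $T(R)$ is a Lie-Rinehart algebra over $R$. Its universal
enveloping algebra \cite{MM,Rin} acts on $R$ through a homomorphism
$$ \varrho\!:\Univ(R,T(R))\to\Diff(R)\;. $$
The image of $\varrho$ is the subalgebra generated by $R$ and $T(R)$, and
we denote it by $\Delta(R)$.

\begin{dfn} \rm \label{dfn2.1}
The algebra $R$ has the {\em Nakai property} if $\varrho$ is surjective,
that is, if $\Delta(R)=\Diff(R)$.
\end{dfn}

We do not require that an operator of order $m$ be a sum of products of at
most $m$ derivations. By Example \ref{ex1.1} (1), the Nakai property passes
to localizations.

\begin{ex} \label{ex2.2} \rm
(1)
If $R$ is normal and $T=T(R)$ is projective, then $\varrho$ is an
isomorphism. This is essentially the observation of Becker and Rego.
To see it, we may assume that $R$ is a domain with fraction field $K$.
By Rinehart's Poincar\'{e}-Birkhoff-Witt theorem \cite{Rin}, the map
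$\gr(\varrho)$ is the inclusion of $S_{R}(T)$ into
$\gr(\Diff(R))\subset S_{K}(T(K))$. The symbol of any operator on $R$ lies
in $S_{R}(T)_{\fq}$ for all primes $\fq$ of height one, because $R_{\fq}$
is regular. Hence it lies in $S_{R}(T)$, and $\gr(\varrho)$ is bijective.

(2)
Moerdijk and Mr\v{c}un \cite[Theorem 4.1]{MM} proved that the universal
enveloping algebras of projective Lie-Rinehart algebras over $R$ are
precisely the cocomplete graded projective Rinehart bialgebras over $R$.
Such a bialgebra is generated by $R$ and its primitive elements, and a
primitive element $a$ satisfies $[a,R]\subset R$. Therefore, if the
extension $R\subset\Diff(R)$ admits a bialgebra structure of this kind,
then $R$ has the Nakai property.
\end{ex}

The following lemma takes care of the primes of height at most one. Its
last assertion, and the use of the conductor, are due to Traves
\cite{Tra}. We include the short proof.

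\begin{lem} \label{lem2.3}
Suppose that $R$ has the Nakai property.
\begin{enumerate}
\item [(i)] The ring $R_{\fq}$ is a field for every minimal prime $\fq$.
\item [(ii)] If $R$ is reduced, with normalization $\bar{R}$ and conductor
$\fc$, then $\fc\,\Diff(\bar{R})\subset\Delta(\bar{R})$.
\item [(iii)] If $R$ is reduced and $\bar{R}$ is regular, then $R=\bar{R}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i)
The Artinian local ring $R_{\fq}$ has a coefficient field $L\supset k$.
The kernel of $R_{\fq}\ten_{L}R_{\fq}\to R_{\fq}$ is nilpotent, so every
$L$-linear endomorphism of $R_{\fq}$ is a differential operator.
Derivations preserve the nilradical in characteristic zero. Thus
$\fq R_{\fq}$ is stable under $\End_{L}(R_{\fq})$, and must be zero.

(ii)
For $c\in\fc$ and $P\in\Diff(\bar{R})$, the operator $cP$ maps $R$ into
$R$. Its restriction lies in $\Diff(R)=\Delta(R)$, and extends to an
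element of $\Delta(\bar{R})$ by Example \ref{ex1.1} (4). This extension
equals $cP$, since an operator on the total ring of fractions is
determined by its restriction to $R$.

(iii)
By Example \ref{ex1.1} (4), the ideal $\fc$ is stable under $T(R)$. Hence
$\fc^{2}$ is stable under $\Delta(R)=\Diff(R)$, and in particular under
$\fc\,\Diff(\bar{R})$. Since $\fc$ contains a non-zero-divisor, Example
\ref{ex1.1} (2) gives $\Diff(\bar{R})(\fc^{2})=\bar{R}$. It follows that
$\fc=\fc^{2}$. A finitely generated idempotent ideal which contains a
non-zero-divisor is the unit ideal.
\end{proof}

\section{Symbols} \label{sec3}

In this section we show that the Nakai property bounds the number of
vector fields needed to span the tangent spaces near a singular point.

Let $(R,\fm)$ be a normal local domain of dimension $e\geq 2$, whose
fraction field $K$ has transcendence degree $d$ over $k$. We abbreviate
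$T(R)$, $\Delta(R)$ and $\Diff(R)$ to $T$, $\Delta$ and $\Diff$. Consider
the graded domains
$$ B\subset A=\gr(\Diff)\subset S_{K}(T(K))\;, $$
where $B$ is the $R$-algebra generated by $T$. They all have the same
fraction field, which we denote by $F$. In general the algebra $A$ is not
noetherian \cite{BGG}.

The ring $R'$ in the next proof is a chart of the blow-up which makes $T$
locally free. That such a blow-up carries a Lie algebroid is known from
the theory of singular foliations, see \cite{Lou,Moh}.

\begin{lem} \label{lem3.1}
Let $V$ be a valuation ring of $F$ which contains $B$, and let $\fa$ be an
ideal of $R$. Then $\sigma(P)\in\fa V$ for every $P\in\fa\Delta$.
\end{lem}

\begin{proof}
The ring $V_{0}=V\cap K$ is a valuation ring of $K$ which contains $R$.
The module $V_{0}T\subset T(K)$ is finitely generated and torsion-free,
hence free. By Nakayama's lemma it has a basis $X_{1},\ldots,X_{d}$
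consisting of elements of $T$. Let $R'\subset V_{0}$ be the $R$-algebra
generated by the coordinates, in this basis, of all the elements of $T$.

For $X\in T$ and $Y=\sum a_{i}X_{i}\in T$ we have
$$ \sum X(a_{i})X_{i}=[X,Y]-\sum a_{i}[X,X_{i}]\;. $$
The right hand side has coordinates in $R'$, so $R'$ is stable under $T$.
Thus $\bigoplus R'X_{i}$ is a Lie-Rinehart algebra over $R'$ which
contains $T$. The subalgebra of $\Diff(K)$ generated by $R'$ and the
$X_{i}$ therefore contains $\Delta$, and it is spanned as a left
$R'$-module by the ordered monomials
$X^{\alpha}=X_{1}^{\alpha_{1}}\cdots X_{d}^{\alpha_{d}}$.

It follows that $P=\sum a_{\alpha}X^{\alpha}$ with $a_{\alpha}\in\fa R'$.
The $X_{i}$ are algebraically independent over $K$ in $S_{K}(T(K))$, so
$\sigma(P)$ is the top degree part of the polynomial
$\sum a_{\alpha}X^{\alpha}$. This lies in $\fa V$, because $V$ contains
$R'$ and the $X_{i}$.
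\end{proof}

With a view to Lemma \ref{lem2.3} (ii), we work under a hypothesis weaker
than the Nakai property.

\begin{prop} \label{prop3.2}
Suppose that $c\,\Diff\subset\Delta$ for some non-zero $c\in R$. Then $A$
is a finite $B$-module, and the ideal $\fm A$ has height at least two.
\end{prop}

\begin{proof}
The normalization $\bar{B}$ of $B$ is the intersection of the valuation
rings of $F$ which contain $B$. It is finite over $B$, since $B$ is
essentially of finite type over $k$. Lemma \ref{lem3.1} with $\fa=R$ gives
$cA\subset\bar{B}$. Hence $A$ is finite over $B$, and in particular
noetherian.

Suppose that $\fm A$ is contained in a prime $\fP$ of height one. Choose a
discrete valuation ring $V$ of $F$ which dominates $A_{\fP}$, with
valuation $v$, and an integer $N>v(c)$. Since $R$ is normal and $e\geq 2$,
there is a regular sequence $x,y\in\fm^{N}$. Consider the right ideal
$$ I=x\Diff+y\Diff\;. $$
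We have $cI\subset\fm^{N}\Delta$. By Lemma \ref{lem3.1}, every $P\in I$
satisfies $v(\sigma(P))\geq N-v(c)>0$. Thus
\begin{equation} \label{eq3.1}
\gr(I)\subset\fP\;.
\end{equation}

Now let $M$ be the right $\Diff$-module $\Diff/x\Diff$. Left multiplication
by $y$ is an endomorphism of $M$, and we claim that it is injective.
Indeed, if $yP\in x\Diff$, then $yP(r)\in xR$ for all $r\in R$. Hence
$P(R)\subset xR$, and $x^{-1}P\in\Diff$. We obtain an exact sequence of
right $\Diff$-modules
\begin{equation} \label{eq3.2}
0\longrightarrow M\stackrel{y}{\longrightarrow} M\longrightarrow
\Diff/I\longrightarrow 0\;.
\end{equation}
As $A$ is a domain, the order filtration has $\gr(M)=A/xA$, and $\fP$ is a
minimal prime of this module.

Recall that for a finitely generated module over a filtered ring with
commutative noetherian associated graded ring, the support of the
associated graded module, and its length at each minimal prime of the
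support, do not depend on the choice of a good filtration
\cite[Appendix D]{HTT}. Give the middle term of (\ref{eq3.2}) the order
filtration, and the outer terms the induced filtrations, which are good.
The associated graded sequence is exact, and its first two terms have the
same finite length at $\fP$. Hence $(A/\gr(I))_{\fP}=0$, which contradicts
(\ref{eq3.1}).
\end{proof}

\begin{cor} \label{cor3.3}
Suppose that $c\,\Diff\subset\Delta$ for some non-zero $c\in R$. Then there
are $d+e-2$ elements of $T$ which generate $T_{\fq}$ for every prime $\fq$
such that $T_{\fq}$ is free. If $e=2$, then $T$ is free.
\end{cor}

\begin{proof}
Put $\ell=d+e-2$. The domain $A$ is finitely generated of transcendence
degree $d$ over $R$, so $\dim A\leq d+e$. Proposition \ref{prop3.2} gives
$$ \dim B/\fm B=\dim A/\fm A\leq\ell\;. $$
The algebra $B/\fm B$ is generated in degree one over the infinite field
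$R/\fm$. By graded Noether normalization and Nakayama's lemma, there are
$X_{1},\ldots,X_{\ell}\in T$ with $B_{m}=\sum X_{i}B_{m-1}$ for all large
$m$.

If $T_{\fq}$ is free, then $B_{\fq}$ is its symmetric algebra. Over the
residue field of $\fq$, the $X_{i}$ thus become linear forms which generate
an ideal of finite codimension in a polynomial ring. They must span the
space of linear forms, so they generate $T_{\fq}$.

If $e=2$, then $\ell=d$, and the $X_{i}$ form a basis of $T_{\fq}$ for
every $\fq$ of height at most one. Since $R$ is normal, the coordinates of
any element of $T$ in this basis lie in $R$.
\end{proof}

\section{Nakai's conjecture for hypersurfaces and surfaces} \label{sec4}

We call an affine algebra a {\em hypersurface} if its spectrum is
locally isomorphic to an effective Cartier divisor in a smooth variety.
The basic example is $k[x_{1},\ldots,x_{n}]/(f)$, for an arbitrary
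non-constant polynomial $f$.

\begin{theo} \label{theo4.1}
A hypersurface has the Nakai property if and only if it is smooth.
\end{theo}

\begin{theo} \label{theo4.2}
Let $R$ be a reduced affine algebra with the Nakai property. Then
$T(\bar{R})$ is free at every prime of $\bar{R}$ of height at most two.
A normal affine algebra of dimension two has the Nakai property if and
only if its module of derivations is projective.
\end{theo}

By Theorem \ref{theo4.2} and Lemma \ref{lem2.3} (iii), Nakai's conjecture
holds for every reduced surface whose normalization satisfies the
Zariski-Lipman conjecture. This applies, for instance, when the
normalization is log canonical \cite{Dru,GK}. Together with Example
\ref{ex2.2}, the two theorems also determine when the
Cartier-Milnor-Moore theorem of \cite{MM} applies to $\Diff(R)$:

\begin{cor} \label{cor4.3}
Let $R$ be a hypersurface, or a normal affine algebra of dimension two.
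The following are equivalent:
\begin{enumerate}
\item [(i)] $\varrho\!:\Univ(R,T(R))\to\Diff(R)$ is surjective,
\item [(ii)] $\varrho$ is an isomorphism,
\item [(iii)] $\Diff(R)$ admits the structure of a cocomplete graded
projective Rinehart bialgebra over $R$,
\item [(iv)] $R$ is normal and $T(R)$ is projective.
\end{enumerate}
For a hypersurface, these conditions hold if and only if $R$ is smooth.
\end{cor}

\begin{proof}[Proof of Theorem \ref{theo4.1}]
A smooth algebra has the Nakai property by Example \ref{ex1.1} (2).
Conversely, let $R$ be a hypersurface with the Nakai property. It is
Cohen-Macaulay, so it is reduced by Lemma \ref{lem2.3} (i). For a prime
$\fq$ of height one, the normalization of $R_{\fq}$ is regular, so
$R_{\fq}$ is regular by Lemma \ref{lem2.3} (iii). By Serre's criterion,
$R$ is normal.

Suppose that $R$ is not smooth, and let $\fp$ be a minimal prime of its
singular locus. Its height $e$ is at least two. Write $R_{\fp}=Q/(f)$,
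where $(Q,\fn)$ is a local ring of a smooth variety of dimension $n$.
Then $\dim Q=e+1$, and the fraction field of $R_{\fp}$ has transcendence
degree $d=n-1$ over $k$. Choose $x_{1},\ldots,x_{n}\in Q$ whose
differentials form a basis of $\Omega_{Q/k}$, and write
$$ df=g_{1}\,dx_{1}+\cdots+g_{n}\,dx_{n}\;,\qquad
   J=(g_{1},\ldots,g_{n})\subset Q\;. $$
Then $T(R_{\fp})$ is the kernel of
$g=(g_{1},\ldots,g_{n})\!:R_{\fp}^{n}\to R_{\fp}$. By the Jacobian
criterion and the choice of $\fp$, the ideal $(f)+J$ is $\fn$-primary.
By Corollary \ref{cor3.3} with $c=1$, there are $n+e-3$ elements of
$\ker(g)$ which generate it at every non-maximal prime of $R_{\fp}$.
We will check that this is excluded by Proposition \ref{propA.1} in the
appendix.

Let $Q\to V$ be a local homomorphism to a discrete valuation ring, with
valuation $v$, such that the image of $f$ is not zero. The completion of
$V$ is a power series ring $L[[s]]$ over a field $L\supset k$, and in it
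$$ \frac{df}{ds}=\sum_{i} g_{i}\,\frac{dx_{i}}{ds}\;. $$
The left hand side has order $v(f)-1$. This gives the classical inequality
\begin{equation} \label{eq4.1}
v(f)>v(J)=\min_{i}v(g_{i})
\end{equation}
(cf.\ \cite{Tei}). It also shows that $J$ is $\fn$-primary. Indeed, a prime
$\fq\neq\fn$ containing $J$ would not contain $f$, and a discrete
valuation ring dominating $Q/\fq$ would violate (\ref{eq4.1}). All
hypotheses of Proposition \ref{propA.1} are therefore satisfied, and we
have reached a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo4.2}]
At primes of height at most one, $\bar{R}$ is regular. Let $\fp$ be a prime
of $\bar{R}$ of height two, and let $c$ be a non-zero-divisor in the
conductor. By Lemma \ref{lem2.3} (ii) and Example \ref{ex1.1} (1) we have
$c\,\Diff(\bar{R}_{\fp})\subset\Delta(\bar{R}_{\fp})$. Hence
$T(\bar{R}_{\fp})$ is free by Corollary \ref{cor3.3}. The last assertion
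follows from this and Example \ref{ex2.2} (1).
\end{proof}

\begin{rem} \rm \label{rem4.4}
(1)
If $R$ is a singular normal hypersurface, then $\Diff(R)$ is not even
finitely generated as a right $\Delta(R)$-module. Indeed, we may assume
that $R$ is a domain. Any operator can be brought into $\Delta(R)$ by left
multiplication with a non-zero element of $R$. Finite generation would
therefore give $c\,\Diff(R)\subset\Delta(R)$ for some $c\neq 0$, and the
proof of Theorem \ref{theo4.1} applies with this $c$.

(2)
We do not know whether the Nakai property forces $T(R)$ to be projective
for every normal $R$ of dimension at least three. Corollary \ref{cor3.3}
holds in that generality, but the argument of the appendix uses in an
essential way that there is only one equation.
\end{rem}

\appendix

\section{Syzygies of a gradient} \label{secA}

In this appendix we prove the result from commutative algebra that was
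used for Theorem \ref{theo4.1}.

\begin{prop} \label{propA.1}
Let $(Q,\fn)$ be a regular local ring, essentially of finite type over $k$,
of dimension $e+1\geq 3$. Let $g_{1},\ldots,g_{n}$ generate an
$\fn$-primary ideal $J$. Let $f\in\fn$ be a non-zero element such that
$v(f)>v(J)$ for every discrete valuation $v$ of the fraction field of $Q$
whose valuation ring dominates $Q$. Put $R=Q/(f)$. Then there are no
$n+e-3$ elements of the kernel of $g\!:R^{n}\to R$ which generate this
kernel at every non-maximal prime of $R$.
\end{prop}

The strict inequality is needed. If $g_{1},g_{2},g_{3}$ is a regular system
of parameters of $Q$ and $f=g_{1}$, then the kernel is free of rank
$2=n+e-3$.

For the proof we put $\ell=n+e-3$, and we assume that such elements exist.
They are the columns of a matrix $X\!:R^{\ell}\to R^{n}$ with $gX=0$. We
will attach to $X$ a complex, and show that its Euler characteristic is
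both positive and zero. Let $\kappa$ be the residue field of $Q$. For a
bounded complex $C$ of $R$-modules with homology of finite length, we
write
$$ \chi(C)=\sum_{i}(-1)^{i}\,\mathrm{length}\,H_{i}(C)\;. $$

The complex is a variant of the familiar complexes for exterior powers of
a module (cf.\ \cite{Leb}). Let $\Lambda$ be any commutative $k$-algebra,
and let $Y\!:\Lambda^{\ell}\to\Lambda^{n}$ and
$g\!:\Lambda^{n}\to\Lambda$ satisfy $gY=0$. View the columns of $Y$ as
linear forms in $S=\Lambda[p_{1},\ldots,p_{n}]=\bigoplus S^{m}$. Let $K(m)$
be the part of weight $m$ of their Koszul complex,
$$ 0\to{\textstyle\bigwedge^{m}}\Lambda^{\ell}\to
   {\textstyle\bigwedge^{m-1}}\Lambda^{\ell}\ten S^{1}\to\cdots\to
   \Lambda^{\ell}\ten S^{m-1}\to S^{m}\to 0\;, $$
with $S^{m}$ in homological degree zero. The derivation
$\partial=\sum g_{i}\,\partial/\partial p_{i}$ annihilates the columns of
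$Y$, so it defines chain maps $K(m)\to K(m-1)$. We put
$$ C(g,Y)=\mathrm{Cone}\big(\partial\!:K(e-1)\to K(e-2)\big)\;. $$
This is a complex of finite free $\Lambda$-modules in degrees
$0,\ldots,e$, and its formation commutes with base change.

\begin{lem} \label{lemA.2}
If $\Lambda$ is local, $g$ is surjective and $\mathrm{im}(Y)=\ker(g)$,
then $C(g,Y)$ is split exact. The complex $C_{R}=C(g,X)$ over $R$ has
homology of finite length, and $\chi(C_{R})>0$.
\end{lem}

\begin{proof}
For the first assertion, choose bases in which $g=(1,0,\ldots,0)$ and the
columns of $Y$ are $p_{2},\ldots,p_{n}$, followed by $\ell-(n-1)=e-2$
zeros. Then $\partial=\partial/\partial p_{1}$ is surjective, since $k$ has
characteristic zero. Up to a shift, $C(g,Y)$ is thus quasi-isomorphic to
the part of weight $e-1$ of the Koszul complex of
$p_{2},\ldots,p_{n},0,\ldots,0$ over $\Lambda[p_{2},\ldots,p_{n}]$. The
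homology of this part is $\bigwedge^{e-1}\Lambda^{e-2}=0$. A bounded exact
complex of free modules is split exact.

The first assertion applies to $X$ at every non-maximal prime of $R$, so
$C_{R}$ has homology of finite length. The ring $R$ has depth $e$, and
$C_{R}$ lies in degrees $0,\ldots,e$. By the acyclicity lemma of Peskine
and Szpiro \cite[Lemme I.1.8]{PS}, we have $H_{i}(C_{R})=0$ for $i>0$.
As $J\subset\fn$, the space $H_{0}(C_{R})\ten\kappa$ is the $(e-2)$-nd
symmetric power of the cokernel of $X\ten\kappa$. This cokernel is not
zero, for otherwise $X$ would be surjective and $g$ would vanish in $R$.
Hence $H_{0}(C_{R})\neq 0$.
\end{proof}

Next we deform $R$ and $X$ together. Lift $X$ to a matrix $\tilde{X}$ over
$Q$. Then $g\tilde{X}=fh$ for a row vector $h\in Q^{\ell}$. Let
$b=(b_{1},\ldots,b_{n})$ be a column of indeterminates, and put
$$ H=\Spec\, Q[b]/(f-gb)\;,\qquad Y=\tilde{X}-bh\;. $$
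(The coordinate ring of $H$ is a forcing algebra in the sense of Hochster
\cite{Hoc}.) On $H$ we have $gY=(f-gb)h=0$. The closed subscheme $b=0$ of
$H$ is $\Spec R$, and there $Y$ restricts to $X$.

\begin{lem} \label{lemA.3}
There is an open neighbourhood $H^{\circ}$ of $\Spec R$ in $H$ such that
$C(g,Y)$ is split exact at every point of $H^{\circ}$ which does not lie
over $\fn$.
\end{lem}

\begin{proof}
Let $\Lambda$ be the local ring of $H$ at the point $(\fn,b)$. It is
Cohen-Macaulay of dimension $e+n$, and $\Lambda/(b)=R$. Let $\fd$ be the
ideal generated by the minors of $Y$ of size $n-1$. At a point of $H$ not
lying over $\fn$, the map $g$ is surjective, so $\ker(g)$ is a free direct
summand of rank $n-1$. At such a point, $\fd$ is the ideal of maximal
minors of an $(n-1)\times\ell$ matrix, and it is the unit ideal exactly
when $\mathrm{im}(Y)=\ker(g)$.

Suppose that a prime $\fq$ of $\Lambda$, minimal over $\fd$, does not
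contain $\fn$. The bound on the height of determinantal ideals
\cite[Theorem 13.10]{Mat} gives
$$ \mathrm{ht}\,\fq\leq\ell-(n-1)+1=e-1\;. $$
Thus $\dim\Lambda/\fq\geq n+1$, and so $\dim\Lambda/(\fq+(b))\geq 1$.
We obtain a non-maximal prime of $R$ which contains the minors of $X$ of
size $n-1$, contrary to our assumption on $X$.

Hence $\fd\Lambda$ contains a power of $\fn$. The same inclusion holds on
an open neighbourhood $H^{\circ}$ of the point $(\fn,b)$. This
neighbourhood contains $\Spec R$, since $R$ is local, and it has the
required property by Lemma \ref{lemA.2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propA.1}]
By Lemma \ref{lemA.2}, it suffices to show that $\chi(C_{R})=0$. We write
$G_{0}$ for the Grothendieck group of coherent sheaves. By d\'{e}vissage,
the Grothendieck group of the coherent sheaves supported on a closed
subset is $G_{0}$ of that subset, with any closed subscheme structure.

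Let $W\to\Spec Q$ be the normalized blow-up of $J$. It is a projective
morphism, and an isomorphism away from $\fn$. Let $W_{0}\subset W$ be the
subscheme defined by $f$, let $Z$ be its reduction, and let $E\subset Z$ be
the reduced fibre over $\fn$. Locally on $W$, the ideal $J$ is generated by
one element $\gamma$, whose zero set is $E$. We may write
$g=\gamma\bar{g}$, where the entries of $\bar{g}$ generate the unit ideal.

The rational function $\bar{f}=f/\gamma$ is regular outside $E$, and by
hypothesis it has positive order along every component of the divisor $E$.
Since $W$ is normal, $\bar{f}$ is regular and vanishes on $E$. It also
vanishes on $Z\setminus E$, where $\gamma$ is a unit. Thus
\begin{equation} \label{eqA.1}
\bar{f}|_{Z}=0\;.
\end{equation}

The local equations $\bar{g}b=\bar{f}$ define a closed subscheme of
$W\times\mathbb{A}^{n}$, which is smooth over $W$ and maps to $H$. Let $P$
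be the inverse image of $H^{\circ}$ in this subscheme, with its smooth
projection $\pi\!:P\to W$. Put $P_{Z}=\pi^{-1}(Z)$ and
$P_{E}=\pi^{-1}(E)$. By (\ref{eqA.1}), and because
$\Spec R\subset H^{\circ}$, setting $b=0$ defines a section
$$ s_{Z}\!:Z\to P_{Z} $$
of $\pi$ over $Z$. It restricts to a section $s_{E}\!:E\to P_{E}$. Both
sections are regular closed immersions, and a local regular sequence
defining the first restricts to one defining the second.

Let $C$ be the pull-back of $C(g,Y)$ to $P$. By Lemma \ref{lemA.3}, it is
locally split exact outside $P_{E}$. For a coherent sheaf $\cF$ on $W$, the
homology sheaves of $C\ten\pi^{*}\cF$ are therefore supported on $P_{E}$,
and their alternating sum is a class $[C\ten\pi^{*}\cF]\in G_{0}(P_{E})$.
This class is additive in $\cF$, because $\pi$ is flat and the terms of
$C$ are free. We obtain a homomorphism
$$ \varphi\!:G_{0}(W)\to\mathbb{Z}\;,\qquad
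   \varphi[\cF]=\chi\big(E,\,Ls_{E}^{*}[C\ten\pi^{*}\cF]\big)\;. $$
Here $Ls_{E}^{*}$ is the derived pull-back, and $\chi(E,-)$ is the Euler
characteristic on the projective $\kappa$-scheme $E$.

We now compute $\varphi[\cF]$ when $\cF$ is a coherent sheaf on $Z$. On
coherent $\cO_{P_{E}}$-modules, the functors $Ls_{E}^{*}$ and $Ls_{Z}^{*}$
agree, as both are computed locally by the same Koszul complex. Moreover
$Ls_{Z}^{*}\pi^{*}\cF=\cF$, and $s_{Z}^{*}C$ is the pull-back of $C_{R}$.
It follows that
$$ Ls_{E}^{*}[C\ten\pi^{*}\cF]=[C_{R}\ten_{R}\cF] $$
in $G_{0}(E)$. The two hypercohomology spectral sequences of the complex
$C_{R}\ten_{R}\cF$ now give
\begin{equation} \label{eqA.2}
\varphi[\cF]=\sum_{i}(-1)^{i}\,\chi\big(C_{R}\ten_{R}H^{i}(W,\cF)\big)\;.
\end{equation}
Both sides are additive in $\cF$, so (\ref{eqA.2}) holds for every
coherent sheaf on $W_{0}$.

Take $\cF=\cO_{W_{0}}$. The morphism $W_{0}\to\Spec R$ is proper, and an
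isomorphism away from the closed point. Hence
$$ \sum_{i}(-1)^{i}[H^{i}(W,\cO_{W_{0}})]=[R]+m[\kappa] $$
in $G_{0}(\Spec R)$, for some integer $m$. The number
$\chi(C_{R}\ten\kappa)$ is the alternating sum of the ranks of the terms of
$C_{R}$. It is zero, because $C_{R}$ is exact at the minimal primes of $R$.
Thus (\ref{eqA.2}) reads
$$ \varphi[\cO_{W_{0}}]=\chi(C_{R})\;. $$
On the other hand, the exact sequence
$$ 0\longrightarrow\cO_{W}\stackrel{f}{\longrightarrow}\cO_{W}
   \longrightarrow\cO_{W_{0}}\longrightarrow 0 $$
shows that $[\cO_{W_{0}}]=0$ in $G_{0}(W)$. Therefore $\chi(C_{R})=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bec}
J. Becker, Higher derivations and integral closure.
{\em Amer. J. Math.} 100 (1978), 495--521.

\bibitem{BGG}
I. N. Bernstein, I. M. Gelfand, S. I. Gelfand,
Differential operators on a cubic cone.
{\em Uspehi Mat. Nauk} 27 (1972), 185--190.

\bibitem{BV}
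P. R. Brumatti, M. O. Veloso, A note on Nakai's conjecture for the ring
$K[X_{1},\ldots,X_{n}]/(a_{1}X_{1}^{m}+\cdots+a_{n}X_{n}^{m})$.
{\em Colloq. Math.} 123 (2011), 277--283.

\bibitem{Dru}
S. Druel, The Zariski-Lipman conjecture for log canonical spaces.
{\em Bull. London Math. Soc.} 46 (2014), 827--835.

\bibitem{GK}
P. Graf, S. J. Kov\'{a}cs, An optimal extension theorem for $1$-forms and
the Lipman-Zariski conjecture.
{\em Doc. Math.} 19 (2014), 815--830.

\bibitem{EGA}
A. Grothendieck, \'{E}l\'{e}ments de g\'{e}om\'{e}trie alg\'{e}brique IV,
quatri\`{e}me partie.
{\em Publ. Math. IH\'{E}S} 32 (1967).

\bibitem{Hoc}
M. Hochster, Solid closure.
{\em Contemp. Math.} 159 (1994), 103--172.

\bibitem{HTT}
R. Hotta, K. Takeuchi, T. Tanisaki,
{\em $D$-modules, Perverse Sheaves, and Representation Theory}.
Birkh\"{a}user, 2008.

\bibitem{Leb}
K. Lebelt, Freie Aufl\"{o}sungen \"{a}u{\ss}erer Potenzen.
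{\em Manuscripta Math.} 21 (1977), 341--355.

\bibitem{LXZ}
R. Li, Z. Xiao, H. Zuo, The Nakai conjecture for isolated hypersurface
singularities of modality $\leq 2$. Preprint.

\bibitem{Lip}
J. Lipman, Free derivation modules on algebraic varieties.
{\em Amer. J. Math.} 87 (1965), 874--898.

\bibitem{Lou}
R. Louis, A series of Nash resolutions of a singular foliation.
Preprint, 2023.

\bibitem{Mat}
H. Matsumura, {\em Commutative Ring Theory}.
Cambridge University Press, 1986.

\bibitem{MM}
I. Moerdijk, J. Mr\v{c}un, On the universal enveloping algebra of a
Lie-Rinehart algebra. Preprint, arXiv, January 2008.

\bibitem{Moh}
O. Mohsen, Blow-up groupoid of singular foliations. Preprint, 2021.

\bibitem{MV}
K. R. Mount, O. E. Villamayor, On a conjecture of Y. Nakai.
{\em Osaka J. Math.} 10 (1973), 325--327.

\bibitem{Nak}
Y. Nakai, High order derivations I.
{\em Osaka J. Math.} 7 (1970), 1--27.

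\bibitem{OAI}
OpenAI, A singular normal affine surface with free tangent sheaf.
Preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{PS}
C. Peskine, L. Szpiro, Dimension projective finie et cohomologie locale.
{\em Publ. Math. IH\'{E}S} 42 (1973), 47--119.

\bibitem{Reg}
C. J. Rego, Remarks on differential operators on algebraic varieties.
{\em Osaka J. Math.} 14 (1977), 481--486.

\bibitem{Rin}
G. S. Rinehart, Differential forms on general commutative algebras.
{\em Trans. Amer. Math. Soc.} 108 (1963), 195--222.

\bibitem{SS}
G. Scheja, U. Storch, Differentielle Eigenschaften der Lokalisierungen
analytischer Algebren.
{\em Math. Ann.} 197 (1972), 137--170.

\bibitem{Sei}
A. Seidenberg, Derivations and integral closure.
{\em Pacific J. Math.} 16 (1966), 167--173.

\bibitem{Sin}
B. Singh, Differential operators on a hypersurface.
{\em Nagoya Math. J.} 103 (1986), 67--84.

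\bibitem{Tei}
B. Teissier, Cycles \'{e}vanescents, sections planes et conditions de
Whitney. {\em Ast\'{e}risque} 7--8 (1973), 285--362.

\bibitem{Tra}
W. N. Traves, Nakai's conjecture for varieties smoothed by normalization.
{\em Proc. Amer. Math. Soc.} 127 (1999), 2245--2248.

\bibitem{YZZ}
S. S.-T. Yau, Q. Zhu, H. Zuo, Nakai conjectures for isolated homogeneous
hypersurface singularities. Preprint.

\end{thebibliography}

\end{document}
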